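\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[subsubsection]{Example}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}\newcommand{\sM}{\mathsf M}
\newcommand{\fra}{\mathfrak a}\newcommand{\fre}{\mathfrak e}\newcommand{\frg}{\mathfrak g}
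\newcommand{\fri}{\mathfrak i}\newcommand{\frp}{\mathfrak p}\newcommand{\frs}{\mathfrak s}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\upH}{\mathrm H}\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\rk}{\mathrm{rk}}\newcommand{\wt}{\widetilde}
\newcommand{\tl}[1]{[\![#1]\!]}\newcommand{\lr}[1]{(\!(#1)\!)}

\begin{document}
\title{Tautological rings of compactified Jacobians of locally planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H40; Secondary 14C05, 14C15, 14M15}
\keywords{Compactified Jacobians; affine Springer fibers; Hilbert schemes}

\begin{abstract}
We determine all relations in rational cohomology among the Chern classes of the Picard complex on the compactified Jacobian of any integral curve with planar singularities. They depend only on the geometric genus and on the multiplicities of the infinitely near points. For the rational curve $x^q=y^p$ with $(p,q)=1$, and more generally for a generic branch of arbitrary orders $p,q$, these classes generate the integral cohomology ring, and we present that ring by explicit relations over $\ZZ$. Finally, the presentation conjectured by Oblomkov and Yun for the affine Springer fiber $\Sp_{q/p}$ holds if and only if $p\le3$ or $q=1$, and we prove a corrected version.
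\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $C$ be an integral projective curve over $\CC$ with planar singularities, and let $J_C$ be its compactified Jacobian. When $C$ is rational with the single singularity $x^q=y^p$, where $(p,q)=1$, we write $J_{q/p}$. Oblomkov and Yun \cite[Theorems 1.1.2, 1.1.3]{OY} gave generators $e_2,\dots,e_p$ of $\upH^*(J_{q/p},\QQ)$, and described the relations by saturating an ideal in equivariant cohomology. Their main conjecture was proved by Ma \cite{Ma2}. Maulik, Shen and Yin \cite[Theorems 6.8, 6.13]{MSY} proved their flatness conjecture and simplified the presentation.

These presentations concern one family of quasi-homogeneous curves, with rational coefficients. Here we find the relations for every $C$. We also prove generation over $\ZZ$, and without coprimality.

\subsubsection{The tautological ring}
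Let $\mathcal F$ be the universal sheaf on $J_C\times C$, trivialized along a smooth point of $C$, and put
$$\cV=\cV_C=-R\,\mathrm{pr}_{1*}\mathcal F\in K^0(J_C).$$
Its Chern classes in cohomology depend neither on the point nor on the degree of the sheaves. The \emph{tautological ring} $R^*(C)\subset\upH^*(J_C,\QQ)$ is the subalgebra that they generate. On $J_{q/p}$, the class $e_{k+1}$ is $\pm k!\,\mathrm{ch}_k(\cV)$; see \cite[\S2.2]{Ki}.

Let $\Lambda=\ZZ[c_1,c_2,\dots]$ be the ring of symmetric functions in the Chern roots. We pair it with $\ZZ[h]=\ZZ[h_1,h_2,\dots]$ so that the monomial symmetric functions $m_\lambda$ are dual to the monomials $h_\lambda=\prod h_{\lambda_i}$. Put $h(z)=1+\sum h_iz^i$. Let $W_n\subset\ZZ[h_1,\dots,h_{n-1}]$ be the $\ZZ$-span of the Wronskians
\begin{equation}\label{wr}
\det\Big([z^{i-1}]\,z^{\alpha_j}h(z)^{\beta_j}\Big)_{1\le i,j\le n},\qquad \alpha_j\in\ZZ_{\ge0},\ \beta_j\in\ZZ.
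\end{equation}
For instance $W_2=\langle1,h_1\rangle$ and $W_3=\langle 1,h_1,h_1^2,h_1^3,h_2\rangle$.

List the multiplicities of all singular points of $C$, including the infinitely near ones, and append $g$ copies of $2$, where $g$ is the geometric genus. Call the resulting list $n_1,\dots,n_r$, and let
$$W(C)=W_{n_1}W_{n_2}\cdots W_{n_r}\subset\ZZ[h]$$
be the span of the products.

\begin{theorem}\label{th:taut}
For every $C$, the kernel of $\Lambda\to\upH^*(J_C,\QQ)$, $c_k\mapsto c_k(\cV)$, is $W(C)^\perp$.

Equivalently, let $\mathbb F$ be the product of the varieties of full flags in $\CC^{n_1},\dots,\CC^{n_r}$. Let $\xi_1,\dots,\xi_N$ be the Chern classes of its $N=\sum n_i$ tautological line bundles, and let $\beta_1,\dots,\beta_N$ be indeterminates. Then $k!\,\mathrm{ch}_k(\cV)\mapsto\sum_j\beta_j\xi_j^k$ $(k\ge1)$ defines an embedding of algebras
$$R^*(C)\hookrightarrow\upH^*(\mathbb F,\QQ)[\beta_1,\dots,\beta_N].$$
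\end{theorem}

\subsubsection{The integral cohomology ring}\label{sss:generic}
Let $p\ge2$ and $q\ge1$, and put $d=\gcd(p,q)$. Following \cite{GMO}, we call a branch \emph{generic of orders $p,q$} if its complete local ring is $\CC\tl{t^p,\gamma}$, where
\begin{equation}\label{generic}
\gamma=t^q+c\,t^{q+1}+\cdots,\qquad c\ne0\ \text{ if }d>1.
\end{equation}
This includes $x^q=y^p$ for $d=1$, and every branch with one Puiseux pair.

\begin{theorem}\label{th:gen}
Let $C$ be rational, and smooth outside one generic branch of orders $p,q$. Then the classes $c_k(\cV)$ generate $\upH^*(J_C,\ZZ)$, and
$$\upH^*(J_C,\ZZ)\cong\Lambda/W(C)^\perp,\qquad \upH_*(J_C,\ZZ)\cong W(C).$$
\end{theorem}

The $e_i$ do not generate over $\ZZ$: already for $p=2$ the ring is a truncated divided power algebra.

To write down generators of the ideal, let $s,s',b_1,b_2,\dots$ be indeterminates. Define $h'(z)=1+s'\tau(z)$, where $\tau(z)$ is obtained by inverting the power series
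\begin{equation}\label{hyp}
z=\frac{s\tau}{1+\tau}+\sum_{i\ge1}b_i(s'\tau)^i.
\end{equation}
We expand the coefficients $h'_k$ in $\ZZ[s^{\pm1},s']\tl{b}$. Put $\delta=\sum\binom{n_i}2$, and define monomial ideals of $\ZZ[s,s']$ by
$$\fra_n=\Big(s^{\binom{n-k}{2}}s'^{\binom{k+1}{2}}:0\le k<n\Big),\qquad \fra=\fra_{n_1}\cdots\fra_{n_r}.$$

\begin{theorem}\label{th:rel}
For $C$ as in Theorem~\ref{th:gen}, the ring $\upH^*(J_C,\ZZ)$ is the quotient of $\Lambda$ by the ideal generated by the $m_\lambda$ having a part $\ge p$, and by the coefficients of all monomials $s^is'^jb^{\mathbf k}$ with $s^is'^j\notin\fra$ (including those with $i<0$) in
$$(s+b_1s')^\delta\sum_\lambda m_\lambda h'_\lambda .$$
\end{theorem}

Giving $s$ and the $b_i$ degree one shows that each such coefficient is a homogeneous element of $\Lambda$.

\subsection{Relation with affine Springer fibers}
For $\gamma$ as in \eqref{generic}, the variety $J_C$ is homeomorphic to the affine Springer fiber of $\gamma$ in the affine Grassmannian of $\mathrm{SL}_p$. Let $\Sp_\gamma$ be the affine Springer fiber in the affine flag variety $\Fl$, and let $\cL_1,\dots,\cL_p$ be the tautological line bundles. The class $\cV$ makes sense on $\Fl$. For $S\subset\{1,\dots,p\}$ put $\cV_S=\cV+\sum_{i\in S}\cL_i$.

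When $\gamma=t^q$, Conjecture 4.3.1 of \cite{OY} predicts that all relations in the equivariant cohomology of $\Sp_{q/p}=\Sp_\gamma$, beyond those of $\Fl$, are pulled back from the $p$ affine Grassmannians. This amounts to using only the intervals $S=\{i+1,\dots,p\}$ in part (2) below.

\begin{theorem}\label{th:flag}
\begin{enumerate}
\item The restriction $\upH^*(\Fl,\ZZ)\to\upH^*(\Sp_\gamma,\ZZ)$ is surjective.
\item Over $\QQ$, its kernel is generated by the classes $P(\cV_S)$, where $P\in W(C)^\perp$ and $S$ runs over all subsets of $\{1,\dots,p\}$.
\item Conjecture 4.3.1 of \cite{OY} holds if and only if $p\le3$ or $q=1$.
\end{enumerate}
\end{theorem}

Part (2) is an affine analogue of Tanisaki's presentation \cite{Ta}, which also runs over all subsets.

\subsection{Methods and earlier work}
Theorem~\ref{th:taut} is proved in Section~\ref{s:blow} by blowing up one point at a time. Blow-ups were used for Euler characteristics by Maulik \cite{Mau}; for recent work on point counts and motivic classes see \cite{Ob,MP}. We adapt the successive approximation of \cite{GKM} and the decomposition of the diagonal of \cite{ES,CEFR}.

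For $J_{q/p}$ with rational coefficients, Theorem~\ref{th:taut} is close to known results. The case $q=p+1$ corresponds to Haiman's operator theorem \cite{H3}, see \cite{CO}. In general the product $W(C)$ parallels the inductive filtration of \cite{GORS}, studied in \cite{Ma1}.

The other three theorems follow from the Cohen--Macaulay property, in every characteristic, of a module of the kind introduced in \cite{GKO} following \cite{BFN}. This is Theorem~\ref{th:CM}. The cells that we use come from \cite{LS,Pi,GMO}. The relations of Theorem~\ref{th:rel} resemble those of Polishchuk and Herbaut \cite{Po,He} for cycles on Jacobians of smooth curves.

For branches that are not generic we determine the tautological ring only. We do not decide for which of them it is the whole cohomology ring.

\section{The tautological ring of $J_C$}\label{s:blow}

\subsection{The blow-up formula}
For a $K$-class $\mathcal U$, let $h(\mathcal U)=\sum m_\lambda(\mathcal U)h_\lambda$. This is the product of $h(u)$ over the Chern roots $u$ of $\mathcal U$. The transpose of $\Lambda\to\upH^*(J_C)$ is
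$$\chi_C:\upH_*(J_C,\ZZ)\to\ZZ[h],\qquad\alpha\mapsto\int_\alpha h(\cV).$$

Let $\sA(Y)$ denote either the Chow group $\CH_*(Y)$, or the sum over $k$ of the weight $-k$ subspaces of $\upH^{BM}_k(Y,\QQ)$. Both theories have proper push-forward, smooth pull-back, Chern classes, refined Gysin maps and homotopy invariance. For $Z\subset Y$ closed, the sequence
\begin{equation}\label{loc}
\sA(Z)\to\sA(Y)\to\sA(Y\setminus Z)\to0
\end{equation}
is exact. In the second theory this holds because $\upH_k^{BM}$ has weights $\ge-k$.

\begin{prop}\label{p:blow}
Let $C'\to C$ be the blow-up of a point $o$ of multiplicity $n\ge2$. Then $\chi_C(\sA(J_C))=W_n\cdot\chi_{C'}(\sA(J_{C'}))$.
\end{prop}

Choose a function $x$ transversal to $C$ at $o$. The completions of $\cO_{C'}$ and $\cO_C$ over $o$ are then $\CC\tl x[\gamma]$ and $\CC\tl x[x\gamma]$ for some $\gamma$, and both have rank $n$ over $\CC\tl x$.

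Let $B=J_{C'}$, in any degree. Completing the universal sheaf $F'$ over $o$ gives a family $M'$ of rank $n$ lattices over $B$, with an endomorphism $\gamma$. Every $x\gamma$-stable lattice in $M'[1/x]$ defines a torsion-free sheaf on $C$ that agrees with $F'$ away from $o$.

Put $V=M'/xM'$. Its Chern classes vanish in cohomology. Indeed, the Cartier divisor cut out by $x$ over $o$ is linearly equivalent to one supported at smooth points $o'$, and the line bundles $F'|_{o'}$ are algebraically trivial.

\subsection{Hecke operators}\label{ss:hecke}
A \emph{chain} is an increasing sequence of lattices $L_i$, $i\in\ZZ$, with $L_{i-n}=xL_i$ and one-dimensional successive quotients. Put $\xi_i=c_1(L_i/L_{i-1})$.

Let $Z_0\to B$ be the bundle of full flags in $V$. It parametrizes chains with $L_0=M'$, and all these chains are $x\gamma$-stable. Given a word $(i_1,\dots,i_k)$ in $\ZZ/n$, construct $Z_l\to Z_{l-1}$ inductively as follows. With $i=i_l$, the $\PP^1$-bundle $\PP(L_{i+1}/L_{i-1})$ parametrizes new choices of $L_i$ in the last chain. Let $Z_l$ be the locus where the new $L_i$ is $x\gamma$-stable. It is the zero scheme of a section of the relative tangent bundle $\Hom(L_i/L_{i-1},L_{i+1}/L_i)$.

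For $j\in\ZZ$, the lattice $L_j$ of the last chain defines $e:Z_k\to J_C$, once the degree of $B$ is chosen suitably. For $g\in\ZZ[\xi_1,\dots,\xi_n]$ we get an operator
$$T:\sA(B)\to\sA(J_C).$$
It pulls back to $Z_0$, multiplies by $g$, applies the smooth pull-back and the Gysin map at each step, and pushes forward by $e$.

\begin{lemma}\label{l:hecke}
For each $T$ there is $w_T\in W_n$ with $\chi_C(T\alpha)=w_T\,\chi_{C'}(\alpha)$. These elements span $W_n$.
\end{lemma}
\begin{proof}
Let $R=\ZZ[\xi_1,\dots,\xi_n,y_1^{\pm1},\dots,y_n^{\pm1}]$. We evaluate $f\in R$ on a chain by setting $y_i=h(\xi_i)$. Let $\omega(f)$ be the integral of $f$ over the flag variety of $\CC^n$. Then $\omega(\xi^\alpha y^\beta)$ is the determinant \eqref{wr}, so $\omega(R)=W_n$.

Put $\Phi_i=h(\cV_{C'}+[M']-[L_i])$, so that $e^*h(\cV_C)=\Phi_j$. We have $\Phi_{i-1}=y_i\Phi_i$, with the indices of $y$ read modulo $n$. Let $\sigma_i$ exchange the indices $i$ and $i+1$ in $R$. A step of type $i$ does not change $\Phi_{i-1}$. Multiplying by the Euler class of the relative tangent bundle and integrating over $\PP^1$ therefore sends $\Phi_{i-1}f$ to $\Phi_{i-1}(f+\sigma_if)$. Thus it sends $\Phi_0f$ to $\Phi_0(f+\sigma_i'f)$, where $\sigma'_i=\sigma_i$ for $i\ne0$ and $\sigma_0'=y_ny_1^{-1}\sigma_0$.

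Write $\Phi_j=y^\beta\Phi_0$. Since $c(V)=1$, the first assertion holds with
$$w_T=\omega\big(g\cdot(1+\sigma'_{i_1})\cdots(1+\sigma'_{i_k})y^\beta\big).$$
The $\sigma_i'$ generate the affine Weyl group, which is transitive on the monomials in $y$ of degree $-j$. The products of the $1+\sigma'_i$ span its group ring. So the $w_T$ span $\omega(R)$.
\end{proof}

\subsection{The strata}
Let $\lambda$ be a partition with at most $n$ parts. Let $\Gr^\lambda\to B$ parametrize lattices $M\subset M'$ such that $x$ has Jordan type $\lambda$ on $M'/M$. Let $\wt S_\lambda\subset\Gr^\lambda$ be the subscheme where $x\gamma M\subset M$ and $M$ generates $M'$ under $\gamma$.

The images $F_i\subset V$ of $x^{-i}M\cap M'$ form a partial flag with $F_{-1}=0$. Let $\bar\gamma\in\fre=\End(V)$ be induced by $\gamma$. In the bundle of partial flags of this type, let $H$ be the closed subscheme where $\bar\gamma F_i\subset F_{i+1}$ for all $i$. Let $H^\circ\subset H$ be the open subset where $F_0$ generates $V$ under $\bar\gamma$. On $H^\circ$,
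\begin{equation}\label{cyc}
\text{an endomorphism of $V$ that commutes with $\bar\gamma$ and kills $F_0$ is zero.}
\end{equation}
Put $\fre_r=\{\phi\in\fre:\phi F_i\subset F_{i+r}\text{ for all }i\}$.

\begin{lemma}\label{l:smooth}
The map $H^\circ\to B$ is smooth of relative dimension $\rk(\fre_1/\fre_0)$. The map $\wt S_\lambda\to H^\circ$ is an iterated torsor under vector bundles, and $\wt S_\lambda\to B$ has relative dimension $\rk(\fre/\fre_0)$.
\end{lemma}
\begin{proof}
For $r\ge0$, the map $[\bar\gamma,-]:\fre/\fre_r\to\fre/\fre_{r+1}$ is surjective on $H^\circ$. Indeed, under the trace pairing its cokernel is dual to the centralizer of $\bar\gamma$ in $\fre_{-r-2}$, which vanishes by \eqref{cyc}. For $r=0$ this map is the fiberwise differential of the equations of $H$, which proves the first assertion.

In a basis of $M'$ adapted to $M$, write $\gamma=\sum\gamma_rx^r$. Then $x\gamma M\subset M$ means that $\gamma_r\in\fre_{r+1}$ for all $r\ge0$. The congruence filtration of $\mathrm{GL}(M')$ exhibits $\Gr^\lambda$ as an iterated torsor over the partial flag bundle, under the bundles $\fre/\fre_r$ for $r\ge1$. Changing the basis by $1+x^r\phi$ fixes $\gamma_0,\dots,\gamma_{r-1}$ and adds $[\bar\gamma,\phi]$ to $\gamma_r$. Hence, once the earlier equations hold, the $r$-th equation is affine on the $r$-th torsor, with surjective linear part. The relative dimensions $\rk(\fre_{r+1}/\fre_r)$, $r\ge0$, add up to $\rk(\fre/\fre_0)$.
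\end{proof}

\begin{lemma}\label{l:diag}
The group $\sA(\wt S_\lambda)$ is spanned by pull-backs from $\sA(B)$ multiplied by polynomials in the Chern classes of the $F_i/F_{i-1}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:smooth} we may replace $\wt S_\lambda$ by $H^\circ$. On $H\times_BH^\circ$, with flags $F'$ and $F$, put $K^r=\bigoplus_i\Hom(F'_i,V/F_{i+r})$. Define commuting maps $d_1,d_2:K^r\to K^{r+1}$ by
$$(d_1\phi)_i=\phi_i-\phi_{i+1},\qquad(d_2\phi)_i=\bar\gamma\phi_i-\phi_{i+1}\bar\gamma.$$
We claim that at every point, the Koszul complex $K^0\to K^1\oplus K^1\to K^2$ is exact in degrees $1$ and $2$.

The dual of $K^r$ consists of the polynomials $\psi=\sum_{i\ge0}\psi_iz^i\in\fre[z]$ with $\psi_i(F_{i+r})=0$ and $\psi_i(V)\subset F_i'$. The transposed maps are $d_1^*\psi=(1-z)\psi$ and $d_2^*\psi=\psi\bar\gamma-z\bar\gamma\psi$. The first is injective, which gives exactness in degree $2$. Suppose that $d_1^*\alpha+d_2^*\beta=0$ with $\alpha,\beta\in(K^1)^*$. Then $\beta(1)$ commutes with $\bar\gamma$ and kills $F_0$, so $\beta(1)=0$ by \eqref{cyc}. Thus $\beta=(1-z)\psi$, where
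$$\psi_i=\sum_{j\le i}\beta_j=-\sum_{j>i}\beta_j.$$
These two expressions show that $\psi\in(K^2)^*$. It follows that $\alpha=-d_2^*\psi$, which proves the claim.

So the kernel $E$ in degree $0$ is a vector bundle of class $K^0-2K^1+K^2$. Its rank is
$$m=\sum_i\rk(F_i/F_{i-1})\,\rk(F_{i+1}/F_i)=\rk(\fre_1/\fre_0).$$
The natural maps $F'_i\to V/F_i$ form a section of $E$ whose zero scheme is the diagonal copy of $H^\circ$. The projection $\mathrm{pr}_1$ is smooth of relative dimension $m$, and it restricts to an open immersion on this zero scheme. The projection $\mathrm{pr}_2$ is proper. Hence
$$\alpha|_{H^\circ}=\mathrm{pr}_{2*}\big(c_m(E)\cap\mathrm{pr}_1^*\alpha\big)\qquad\text{for }\alpha\in\sA(H).$$
Expand $c_m(E)$ in Chern classes from the two factors, and use base change. The right side then has the required form. Finally, $\sA(H)\to\sA(H^\circ)$ is surjective by \eqref{loc}.
\end{proof}

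\subsubsection{Proof of Proposition~\ref{p:blow}}
By Lemma~\ref{l:hecke}, it suffices to show that the images of the operators $T$ span $\sA(J_C)$. Let $S_\lambda\subset J_C$ be the set of sheaves $F$ such that $\cO_{C'}F/F$ has Jordan type $\lambda$. Finitely many of these sets cover $J_C$, and $\wt S_\lambda\to S_\lambda$ is bijective. Order the partitions first by size, and then by a total order refining dominance.

We attach a word to $\lambda$. Identify the lattice $\bigoplus x^{\mu_i}\CC\tl x$ with the vertex $\mu$ of the apartment $\RR^n/\RR$. Alcoves then correspond to chains. Take $\varepsilon>0$ small, and a generic vector $\varrho$ much smaller than $\varepsilon$. The segment from $\varepsilon\lambda+\varrho$ to $(1-\varepsilon)\lambda+\varrho$ crosses exactly the walls that strictly separate $0$ from $\lambda$. The type of the resulting gallery is therefore a reduced word for the shortest element in the double coset of $\lambda$. Form $Z_k$ for this word, and take $j=-|\lambda|$.

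Consider first the Bott--Samelson tower of all galleries of this type, with no stability imposed. Its lattice $M=L_j$ lies in the closure of $\Gr^\lambda$. It lies in $\Gr^\lambda$ exactly when no step repeats the previous chain. This open part of the tower is the bundle over $\Gr^\lambda$ of full flags of $V$ refining $F_\bullet$.

On this open part, all the chains are $x\gamma$-stable as soon as $M$ is, scheme-theoretically. To see this, choose locally a basis in which the gallery is the standard one. The matrix unit $x^rE_{il}$ preserves the lattice $\mu$ if and only if $r+\mu_l-\mu_i\ge0$. For the matrix units in $x\End(M')\cap\End(M)$, this affine function is at least $1$ at $0$ and at least $0$ at $\lambda$. So it is positive on our segment, and hence on each alcove of the gallery.

For $F\in e(Z_k)$ we have $\cO_{C'}F\subset F'$. Thus $S_\lambda\subset e(Z_k)\subset S_{\le\lambda}$, and $S_{\le\lambda}$ is closed by induction. Moreover, $e^{-1}(S_\lambda)$ is the bundle over $\wt S_\lambda$ of full flags refining $F_\bullet$. By Lemma~\ref{l:smooth} it is smooth over $B$ of relative dimension $\binom n2$, which is the relative dimension of $Z_0$. So along it each of the $k$ equations has nonzero fiberwise differential, and the iterated Gysin map is the smooth pull-back.

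Integrating the polynomials $g$ over the refinements of $F_\bullet$ gives all polynomials in the Chern classes of the $F_i/F_{i-1}$. The map $\wt S_\lambda\to S_\lambda$ is proper and bijective, so it is surjective on $\sA$. By Lemma~\ref{l:diag}, the classes $T\alpha\in\sA(S_{\le\lambda})$ therefore restrict to a spanning set of $\sA(S_\lambda)$. Induction on $\lambda$, using \eqref{loc}, finishes the proof.\qed

\subsubsection{Proof of Theorem~\ref{th:taut}}
On the Jacobian of the normalization we have $c(\cV)=e^\Theta$, so $h(\cV)=e^{h_1\Theta}$. The rational image of $\chi$ is therefore $W_2^g\otimes\QQ$. Chern classes are Hodge classes, so by strictness $\chi_C$ has the same image on $\upH_*(J_C,\QQ)$ as on its lowest weight part. By Proposition~\ref{p:blow} this image is $W(C)\otimes\QQ$, which proves the first statement.

The space $W(C)$ is spanned by the integrals over $\mathbb F$ of $\xi^\alpha h(\sum\beta_j\cL_j)$, where $c_1(\cL_j)=\xi_j$ and $\beta\in\ZZ^N$. By Poincar\'e duality, $P\in W(C)^\perp$ if and only if $P(\sum\beta_j\cL_j)=0$ for all $\beta$. This is the second statement.\qed

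\smallskip
Applying Proposition~\ref{p:blow} to Chow groups instead gives
\begin{equation}\label{chow}
\chi_C(\CH_*(J_C))=W(C)\qquad\text{if $C$ is rational.}
\end{equation}

\begin{exam}
The group $W_4$ has the basis
$$h_1^i\ (0\le i\le6),\quad h_1^ih_2\ (0\le i\le 3),\quad h_3,\quad h_1h_3-h_2^2,\quad h_1^2h_3-2h_1h_2^2.$$
The branch $(t^4,t^6+t^7)$ has multiplicities $4,2,2$. The graded ranks of $W_4W_2^2$ are $1,1,2,3,4,4,4,3,1$. These are the Betti numbers found by Piontkowski; see the table in \cite[\S7.2]{OY}. The singularity $x^6=y^4$, which has two branches, has the same multiplicities and hence the same tautological ring.
\end{exam}

\section{The integral cohomology rings: generators}

\subsection{Cells}
Fix $\gamma$ as in \eqref{generic} and put $x=t^p$. If $p\mid q$, we may replace $\gamma$ by $(\gamma-t^q)/c$. So we assume that $p\nmid q$. For $k>0$ with $k\equiv q\pmod p$, put $\gamma_k=t^{k-q}\gamma$.

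Let $\Gr$ and $\Fl$ be the spaces of $\CC\tl x$-lattices and of chains in $\CC\lr t$, and let $\pi(L_\bullet)=L_p$. Let $X_k\subset\Gr$ and $\Sp_k\subset\Fl$ be the $\gamma_k$-stable loci. Multiplication by $t$ identifies the connected components of $\Gr$, and those of $\Fl$, compatibly with all constructions below. In non-equivariant homology we always make this identification, and so work with one component.

One component of $X_q$ maps homeomorphically onto $J_C$ (see \cite{Be} and \cite[\S2.3]{OY}). The class $\cV$ becomes $[\CC\tl t]-[L]$, up to a trivial class. By Bott \cite{Bo}, the corresponding map $\chi$ is an isomorphism $\upH_*(\Gr,\ZZ)\cong\ZZ[h_1,\dots,h_{p-1}]$.

\subsubsection{Fixed points}
Let $\frg_D$ be the space of $\CC\lr x$-linear maps $t^n\mapsto\phi(n)t^{n+D}$, where $\phi:\ZZ/p\to\CC$. Put $\fri_D=\prod_{D'\ge D}\frg_{D'}$. Then $I=\fri_0^\times$ is an Iwahori subgroup, with torus $T=\frg_0^\times$. Let $u_n$, $n\in\ZZ/p$, be the weights of $T$.

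The $T$-fixed chains correspond to the $a\in\ZZ^p$ with distinct residues modulo $p$, by the rule $L_i/L_{i-1}=\CC t^{a_i}$. The fixed lattices correspond to such $a$ up to order; we take $a$ decreasing. To treat both cases together, put
$$\tilde a_i=a_i,\quad\kappa=\tfrac32\quad\text{for }\Gr;\qquad\qquad\tilde a_i=a_i+\big(1-\tfrac1{2p}\big)i,\quad\kappa=\tfrac12\quad\text{for }\Fl.$$
Let $E(i,D)\in\frg_D$ be the matrix unit $t^{a_i}\mapsto t^{a_i+D}$, and let $j$ be the index with $a_j\equiv a_i+D$. The stabilizer $\frp_a$ of the fixed point $a$ is spanned by matrix units, and
\begin{equation}\label{root}
E(i,D)\in\frp_a\iff D\ge\tilde a_j-\tilde a_i .
\end{equation}
For $i\ne j$ and $k\in\ZZ$, the difference $\tilde a_j-\tilde a_i$ is neither $0$ nor $k+\kappa$. For $D\equiv a_j-a_i$ we have
\begin{equation}\label{short}
\begin{aligned}
\tilde a_j-\tilde a_i<k+\kappa,\quad D\ge k\quad&\Longrightarrow\quad E(i,D)\in\frp_a,\\
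\tilde a_j-\tilde a_i>k+\kappa,\quad D\le k+1\quad&\Longrightarrow\quad E(i,D)\notin\frp_a.
\end{aligned}
\end{equation}
For $\Gr$ this holds because $p\ge2$. For $\Fl$ it holds because $|\tilde a_j-\tilde a_i-D|>\frac12$.

Put $\nu(v)=\sum_{i,j}|v_i-v_j|$. The other fixed points in the closure of the orbit $Ia$ arise by repeatedly replacing $(a_i,a_j)$ with $(a_i+D,a_j-D)$, where $0<D<\tilde a_j-\tilde a_i$. They all have smaller $\nu(\tilde a)$.

Call $(a,k)$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $E(i,k)\in\frp_a$ for all $i$;
\item[(A2)] each residue class modulo $d$ contains some $a_i$ with $E(i,k+1)\in\frp_a$.
\end{enumerate}
Summing \eqref{root} over $i$ shows that (A1) forces $k\ge0$. If $d=1$, then (A2) follows, by taking $\tilde a_i$ maximal.

For $k\ge0$, let $Y_k$ be the space of pairs consisting of $\phi\in\fri_k$ and a $\phi$-stable lattice (respectively chain). Its part $Y_{k,a}$ over $Ia$ is a vector bundle with fiber $\fri_k\cap\frp_a$. As usual, we work over finite unions of Schubert varieties and modulo a high power of $x$, so that all spaces have finite type. The fiber of $Y_k\to\fri_k$ over $\gamma_k$ is $X_k$ (respectively $\Sp_k$). Let $C_a$ be the intersection of this fiber with $Ia$.

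\begin{lemma}\label{l:cell}
If $(a,k)$ is not admissible, then $C_a$ is empty. Otherwise $Y_{k,a}\to\fri_k$ is smooth along $C_a$, and $C_a$ is a smooth variety whose Chow group and Borel--Moore homology are both $\ZZ[C_a]$.
\end{lemma}
\begin{proof}
Let $O$ be the conjugacy class of $\gamma_k$ under $I_+=1+\fri_1$. The bracket with $t^k$ sends $\phi\in\frg_D$ to $\phi(n)-\phi(n+k)$. Its image consists of the functions with sum zero on each class modulo $d$, and its kernel consists of the functions on $\ZZ/d$. Every element of $O$ has leading term $t^k$, and its next term has sum $cp/d$ on each class. Hence $O\cap\frp_a\ne\emptyset$ forces (A1) and (A2).

The image of $O$ modulo $\fri_{D+1}$ is a torsor over its image modulo $\fri_D$, under the space $\frs_D\subset\frg_D$ of initial terms of $[\gamma_k,\fri_1]$. For $D>k$, this space contains $[t^k,\frg_{D-k}]$. For $D\ge k+2$, it also contains the functions $c(\phi(n)-\phi(n+1))$, where $\phi$ is a function on $\ZZ/d$. So for $D\ge k+2$ it contains all functions with total sum zero.

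Now let $(a,k)$ be admissible. Then $\frg_k\subset\frp_a$, and $\frs_D+(\frp_a\cap\frg_D)=\frg_D$ for all $D>k$. For $D=k+1$ this is (A2). For larger $D$, use that $E(i,D)\in\frp_a$ when $\tilde a_i$ is maximal. This surjectivity proves the smoothness assertion. It also shows that $O\cap\frp_a$ is an iterated torsor under vector spaces over a point. Finally, $\{g\in I_+:g^{-1}\gamma_kg\in\frp_a\}$ is a torsor under a unipotent group over both $O\cap\frp_a$ and $C_a$.
\end{proof}

Thus for $X_k$ and $\Sp_k$, the Chow group equals the homology, and both are free on the admissible $a$.

\subsection{A module over the ring of alternants}
Let $\cN_k=\CH_*^T(Y_k)$. It is spanned over $\ZZ[u]$ by the classes $v_{a,k}$ of the closures of the $Y_{k,a}$. Push forward to $\fri_k\times\Fl$ (respectively $\fri_k\times\Gr$), use homotopy invariance, and localize to the fixed points. This gives a map $\cN_k\to\bigoplus_a\QQ(u)[a]$, where $\xi_i$ acts on $[a]$ by $u_{a_i}$. Comparing the Euler classes of $\fri_k/(\fri_k\cap\frp_a)$ and $\fri_0/(\fri_0\cap\frp_a)$, we get
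\begin{equation}\label{lead}
v_{a,k}=\prod_{\tilde a_j>\tilde a_i}(\xi_j-\xi_i)^{-d_{ij}}\,[a]+(\text{terms with smaller }\nu),
\end{equation}
where $d_{ij}$ is the number of $D\equiv a_j-a_i\pmod p$ with $0<D<\min(k,\tilde a_j-\tilde a_i)$. So the $v_{a,k}$ form a basis, and the map is injective.

By Lemma~\ref{l:cell}, Gysin restriction to the fiber over $\gamma_k$ maps $\cN_k$ onto $\upH_*(X_k)$, respectively $\upH_*(\Sp_k)$. The images $\bar v_{a,k}$ with $(a,k)$ admissible form a basis. Every other $\bar v_{a,k}$ is a combination of basis elements with smaller $\nu$.

Take $R$ as in Lemma~\ref{l:hecke}, with $n=p$. Let $A=\Alt(R)$ be the group of alternating elements, and let $\Delta=\prod_{i<j}(\xi_j-\xi_i)\in A$. On fixed points, let $y_i$ add $p$ to $a_i$, and let $\sigma_i$ exchange $a_i$ and $a_{i+1}$. Call an operator $\cN_k\to\cN_{k'}$ \emph{geometric} if restriction to the fibers intertwines it with an operator on homology.

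\begin{lemma}\label{l:act}
For $\Fl$, the ring $R$ acts on $\cN_k$ by geometric operators. For both $\Gr$ and $\Fl$, and for $F\in A$, the operator $F/\Delta$ maps $\cN_k$ to $\cN_{k+p}$ and is geometric. For $F=\Delta$, it induces the push-forward along the inclusion of the fibers.
\end{lemma}
\begin{proof}
The operators used below are composed of Chern classes, flat pull-backs, Gysin maps and proper push-forwards. Hence they commute with restriction to fibers. We identify $\fri_k$ with $\fri_{k+p}$ by multiplication by $x$. This embeds $Y_k$ in $Y_{k+p}$, which gives the last assertion.

On $\Fl$, one step as in Section~\ref{ss:hecke} acts by $1+\sigma_i$. Reindexing the chains acts by $[a]\mapsto[a_2,\dots,a_p,a_1-p]$. These operators and the inverse of the last one generate the action of $S_p$ and of the $y_i^{\pm1}$.

If $\phi$ preserves $L_p$, then $x\phi$ preserves every chain through $L_p$. So $\pi^*$ maps $\cN_k$ for $\Gr$ to $\cN_{k+p}$ for $\Fl$. On fixed points,
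\begin{equation}\label{pipi}
\pi_*f\pi^*=\Alt(f)/\Delta\quad(f\in R),\qquad\qquad\pi^*\pi_*=\Delta^{-1}\sum_{w\in S_p}w.
\end{equation}
This settles the case of $\Gr$.

On $\Fl$, the $\PP^1$-correspondence with no equation imposed gives $\partial_i=(\xi_{i+1}-\xi_i)^{-1}(1+\sigma_i):\cN_0\to\cN_p$. We have
$$\partial_iy_i-y_{i+1}\partial_i=\frac{y_i-y_{i+1}}{\xi_{i+1}-\xi_i}.$$
Conjugating by $S_p$ shows that every $(y_i-y_j)/(\xi_j-\xi_i)$ maps $\cN_0$ to $\cN_p$. Since $F\in(\xi_i-\xi_j,y_i-y_j)R$, so does $F/(\xi_j-\xi_i)$.

Let $[a^0]\in\cN_0$ be the class of a chain fixed by $I$, and put $\beta=(F/\Delta)[a^0]$. Each $\xi_i$ acts on $\beta$ by the scalar $u_{a^0_i}$. We have just shown that the scalars $\Delta/(\xi_j-\xi_i)$ multiply $\beta$ into $\cN_p$. They have no common factor in $\ZZ[u]$, and $\cN_p$ is free. Hence $\beta\in\cN_p=\CH_*^I(Y_p)$.

It remains to convolve with $\beta$, as in \cite{BFN,GKO}. Over $Y_k$, or over one of its fibers, the frames of the chain form an $I$-torsor $Q$, and $x\phi$ is a section of $Q\times^I\fri_p$. Given a class $\alpha$, form its twisted product with $\beta$ on $Q\times^IY_p$. Pull this back along the section $x\phi$, and push forward by forgetting the first chain. This is a geometric operator $\cN_k\to\cN_{k+p}$. In $\CH^T_*(\Fl)$ it is the usual convolution $\alpha\mapsto\alpha*\beta$. Convolution with $\alpha$ on the left commutes with $R$, and $\alpha*[a^0]=\alpha$. So the operator is $F/\Delta$.
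\end{proof}

Let $\cA=\ZZ\oplus A\oplus A^2\oplus\cdots$, where $A^l\subset R$ is the span of the $l$-fold products. Let $F\in A^l$ act by $F/\Delta^l$. By Lemma~\ref{l:act}, this makes
$$\sM=\bigoplus_k\upH_*(X_k,\ZZ),\qquad\text{respectively}\qquad\sM=\bigoplus_k\upH_*(\Sp_k,\ZZ),$$
a graded $\cA$-module. The sums run over $k>0$ with $k\equiv q\pmod p$.

\subsection{The Cohen--Macaulay property}

\begin{theorem}\label{th:CM}
For every algebraically closed field $\kk$, and in both cases, $\sM_\kk=\sM\otimes\kk$ is a finitely generated Cohen--Macaulay module of dimension $p$ over a finitely generated subalgebra of $\cA_\kk$.
\end{theorem}
\begin{proof}
Attach to $(a,k)$ the point $(\tilde a,k+\kappa)$ in the $p$-dimensional space $(\RR^p/\RR)\oplus\RR$, with coordinates $(v,\theta)$. As $k$ runs over all integers congruent to $q$, these points fill finitely many cosets of the lattice $p\big((\ZZ^p/\ZZ)\oplus\ZZ\big)$. They avoid the hyperplanes $v_i=v_j$ and $v_j-v_i=\theta$, for $i\ne j$. By \eqref{short}, admissibility depends only on the coset and on the chamber $\cC$ of this arrangement.

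On an admissible chamber, (A1) and (A2) impose $v_j-v_i<\theta$ along the edges of a strongly connected graph on $\{1,\dots,p\}$. So $\overline\cC$ is the cone over a bounded polytope in $\{\theta=1\}$. The facets of this polytope have equations $v_j-v_i=0$ or $v_j-v_i=1$, so its vertices are integral.

For $\lambda\in\ZZ^p$ put
$$r_\lambda=\sum_{\mu\in S_p\lambda}\ \frac{y^\mu}{\prod_{\mu_j>\mu_i}(\xi_j-\xi_i)}\ \in A/\Delta.$$
Let $S$ be the polynomial ring over $\kk$ on finitely many $r_\lambda$, one for each $S_p$-orbit that meets the integral points of these polytopes. Put $\nu'(v,\theta)=\sum_{i\ne j}|v_j-v_i-\theta|$. Filter $\sM_\kk$ by the values of $(\nu,\nu')$ on its basis, ordered lexicographically. Give $r_\lambda$ the weight obtained by evaluating $(\nu,\nu')$ at $p(\lambda,1)$.

Let $\mu$ be the rearrangement of $\lambda$ that is ordered like $\tilde a$. By \eqref{lead} and the triangle inequality for $\nu$,
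$$r_\lambda v_{a,k}=c\,v_{a+p\mu,k+p}+(\text{basis elements with smaller }\nu),\qquad c\in\ZZ[u].$$
Let $\cC$ be the chamber of an admissible $(a,k)$. If $(\mu,1)\notin\overline\cC$, then the triangle inequality for $\nu'$ is strict, so $r_\lambda\bar v_{a,k}=0$ in $\mathrm{gr}\,\sM_\kk$.

If $(\mu,1)\in\overline\cC$, then $(a+p\mu,k+p)$ lies in the same coset and chamber, and we claim that $c=1$. Take a pair with $\tilde a_j>\tilde a_i$, and use \eqref{short}.
\begin{itemize}
\item If $\tilde a_j-\tilde a_i<k+\kappa$, then $d_{ij}$ counts the $D$ with $0<D<\tilde a_j-\tilde a_i$. It increases by $\mu_j-\mu_i$, which is $0$ or $1$.
\item Otherwise $d_{ij}$ counts the $D$ with $0<D<k$. It increases by $1$, and $\mu_j>\mu_i$.
\end{itemize}
In both cases the increase is the exponent of $\xi_j-\xi_i$ in the denominator of $y^\mu$ in $r_\lambda$. This proves the claim.

Hence $\mathrm{gr}\,\sM_\kk$ is a finite direct sum of $S$-modules, each spanned by the points of one coset in one cone $\overline\cC$. On such a summand, $r_\lambda$ acts by translation by $p(\mu,1)$ if that vector lies in $\overline\cC$, and by zero otherwise. Choose a finer lattice containing the coset. Our module is a direct summand of the semigroup ring of $\overline\cC$ for the finer lattice. That ring is finite over $S$, and it is Cohen--Macaulay of dimension $p$ by Hochster's theorem on normal semigroup rings \cite{Ho}.

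So $\mathrm{gr}\,\sM_\kk$ is finitely generated and Cohen--Macaulay of dimension $p$. Then $\sM_\kk$ is finitely generated over $S$, with the same Hilbert series. The filtered Koszul complex shows that its projective dimension is no larger. It is therefore Cohen--Macaulay too.
\end{proof}

\subsubsection{The Hilbert scheme}\label{sss:hilb}
Let $\Hilb$ be the Hilbert scheme of $p$ points on $\mathrm{Spec}\,\ZZ[z,y^{\pm1}]$. We use two facts.

First, $\Hilb=\mathrm{Proj}\,\cA$; see \cite{H1}, and \cite{ESk} for an arbitrary base. The alternant of $f_1\otimes\cdots\otimes f_p$ corresponds to the section $f_1\wedge\dots\wedge f_p$ of $\cO(1)$.

Second, consider the quotients $B$ of length $p$ supported at one point $(z_0,y_0)$, over any field. Put $r=\dim B/(z-z_0)B$. Those with a given lexicographic initial ideal, for $y-y_0>z-z_0$, have constant $r$ and form an affine space of dimension $p-r$ \cite[Corollary 3.1]{CV}. The section $\Delta$ is nonzero at $B$ exactly when $r=1$.

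\begin{cor}\label{c:ext}
The element $\Delta$ is a non-zero-divisor on $\sM_\kk$. Suppose that $v\in\sM_\kk[\Delta^{-1}]$ is homogeneous and $v\notin\sM_\kk$. Then there is a cell with $r=2$, in some punctual Hilbert scheme, on whose closure every homogeneous $F\in\cA_\kk$ with $Fv\in\sM_\kk$ vanishes.
\end{cor}
\begin{proof}
The image of $\cA_\kk$ in $\End_S(\sM_\kk)$ is finite over $S$. By Theorem~\ref{th:CM}, each associated prime of $\sM_\kk$ defines a projective subvariety of $\Hilb_\kk$ of dimension $p-1$. This subvariety lies in a fiber of the Hilbert--Chow map. By the second fact above, that fiber is punctual, and $r=1$ at the generic point. So $\Delta$ lies in no associated prime.

Each $\sM_\kk/\Delta^N\sM_\kk$ is then Cohen--Macaulay of dimension $p-1$. Hence the support of the class of $v$ in $\sM_\kk[\Delta^{-1}]/\sM_\kk$ contains a variety of dimension $p-2$, lying in a punctual fiber and in $\{\Delta=0\}$. Such a variety is the closure of a cell with $r=2$.
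\end{proof}

\subsubsection{Proof of Theorems~\ref{th:gen} and \ref{th:flag}(1)}
The $X_k$ exhaust $\Gr$, and the $\Sp_k$ exhaust $\Fl$. By Lemma~\ref{l:act} and Corollary~\ref{c:ext}, the maps $\upH_*(X_k,\kk)\to\upH_*(\Gr,\kk)$ and $\upH_*(\Sp_k,\kk)\to\upH_*(\Fl,\kk)$ are injective for every $\kk$. The integral homology groups are free, so the maps are split injective over $\ZZ$. The restriction maps in cohomology are therefore surjective. By Bott's theorem, $\chi_C$ embeds $\upH_*(J_C,\ZZ)$ as a direct summand of $\ZZ[h]$. All homology classes are algebraic, so its image is $W(C)$ by \eqref{chow}.\qed

\section{The cohomology rings: relations}

\subsection{Relations for $J_C$}
Let $g(z)=1+\sum g_iz^i$ have indeterminate coefficients, and put $\rho=s+b_1s'$. For $v\in\ZZ[h]$, write $v(gh')$ for its value on the series $g(z)h'(z)$.

\begin{lemma}\label{l:node}
The elements $\rho^\delta v(gh')$, $v\in W(C)$, generate the ideal $\fra\,\ZZ[s,s',b,g]$.
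\end{lemma}
\begin{proof}
It suffices to prove this for $W_n$, with $\binom n2$ and $\fra_n$ in place of $\delta$ and $\fra$. Work modulo $\tau^n$, with $z$ given by \eqref{hyp} and $y=g(z)(1+s'\tau)$. Since $z=\rho\tau+\cdots$, the product of $\rho^{\binom n2}$ and the Wronskian \eqref{wr} is the determinant of the $z^{\alpha_j}y^{\beta_j}$ in the basis $\tau^i$.

The algebra generated by $z$ and $y^{\pm1}$ is also generated by $X=s\tau/(1+\tau)$ and $Y=s'\tau$. As $XY=sY-s'X$, it is spanned by $1$ and the powers of $X$ and of $Y$. A determinant formed from $1$, from $k$ distinct powers of $Y$, and from $n-1-k$ distinct powers of $X$ is divisible by $s^{\binom{n-k}2}s'^{\binom{k+1}2}$. For the lowest powers it equals this monomial up to sign.
\end{proof}

Let $U\subset\Hilb_\kk$ be the affine space of ideals $(z^p,y-h(z))$. Let $Z$ be its closure, and put $\eta=y-1$.

\begin{lemma}\label{l:bdry}
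In the punctual Hilbert scheme at $(0,1)$, the closure of each cell with $r=2$ contains an ideal that contains $z\eta$.
\end{lemma}
\begin{proof}
These cells are indexed by the nilpotency order $N$ of $z$, where $p/2\le N<p$. For $N=\lceil p/2\rceil$, the cell contains $(z-c\eta^2,\eta^p)$ for $c\ne0$, and these ideals tend to $(z,\eta^p)$.

For larger $N$, the cell contains no curvilinear scheme. Its closure is then a component of the non-curvilinear locus, since that locus has dimension at most $p-2$. So the closure is stable under the connected group of coordinate changes. For general $c$, the cell contains $(XY,X^{N-1}-cY^{p-N+1})$, where $X=z-\eta$ and $Y=\eta$. Now change coordinates.
\end{proof}

\subsubsection{Proof of Theorem~\ref{th:rel}}
The series $\sum m_\lambda h_\lambda$ is multiplicative in $h(z)$. Hence a polynomial $v$ is orthogonal to the proposed ideal if and only if it involves only $h_1,\dots,h_{p-1}$, and the expansion of $\rho^\delta v(gh')$ involves only monomials of $\fra$. By Lemma~\ref{l:node} and Bott's theorem, this holds for $v\in W(C)$. So the proposed ring surjects onto the free group $\upH^*(J_C,\ZZ)$. It remains to show, for each $\kk$, that every such $v\in\kk[h]$ lies in $W(C)\otimes\kk$.

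Set $b_i=g_i=0$ for $i\ge p$. By Lemma~\ref{l:node},
\begin{equation}\label{formal}
v(gh')=\sum_l c_l\,v_l(gh'),\qquad v_l\in W(C),\quad c_l\in\kk\tl{s,s',b,g},
\end{equation}
after inverting $\rho$. View $v$ as a function on $U$, and let $P\in Z$ be an ideal containing $z\eta$. We claim that $v\in W(C)\cdot\cO_{Z,P}$.

Put $Y=y/g(z)-1$ and $X=z-\sum b_iY^i$. Let $\cY\subset Z\times\mathbb A^{2p}$ be the locus of those $(P';s,s',b,g)$ with $XY-sY+s'X\in P'$. It is the zero scheme of a section of the rank $p-1$ bundle with fibers $(z,\eta)/P'$. At $(P,0)$, the partial derivatives with respect to $s,s',b_i,g_i$ are
$$-\eta,\qquad z,\qquad-\eta^{i+1},\qquad-z^{i+1}.$$
These span the fiber. So near $(P,0)$ the scheme $\cY$ is smooth over $Z$, and hence reduced of pure dimension $2p$.

Consider the part of $\cY$ over $U$. Where $\rho\ne0$, the implicit function theorem gives $h\equiv gh'$ modulo $z^p$. Where $\rho=0$, the linear term in $z$ of the equation gives $s'=0$, and hence $s=0$. Then one of $X,Y$ has order one in $z$, and the other vanishes modulo $z^{p-1}$. For given $b$ and $g$ this leaves at most a curve in $U$. So the locus $\rho=0$ has dimension less than $2p$.

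Thus $h\equiv gh'$ on a dense open subset of a neighborhood of $(P,0)$ in $\cY$. By \eqref{formal}, $v\in W(C)\cdot\widehat\cO_{\cY,(P,0)}$. The claim follows by faithful flatness.

Now embed each $\upH_*(X_k,\kk)$ in $\kk[h]$ by $\chi$. By \eqref{pipi} and localization, $\Alt(f)\in A$ acts by multiplication by $\omega(f)$, which is the restriction of $\Alt(f)/\Delta$ to $U$. So $\sM_\kk$ is a module over the homogeneous coordinate ring of $Z$. Regard $v$ as an element of $\sM_\kk[\Delta^{-1}]$ in the degree $k=q$. By the claim, for each $P$ as above there is $F$ with $F(P)\ne0$ and $Fv\in\sM_\kk$. Corollary~\ref{c:ext} and Lemma~\ref{l:bdry} give $v\in\upH_*(X_q,\kk)=W(C)\otimes\kk$.\qed

\subsection{Relations for $\Sp_\gamma$}
We now use complex coefficients. We need Haiman's theorem \cite{H2} in the following form. There is a vector bundle of algebras $\cP$ on $\Hilb_\CC$, generated by the global sections $R$, such that $(f,g)\mapsto\Alt(fg)$ is a perfect pairing $\cP\otimes\cP\to\cO(1)$. Its fiber at $B$ is a quotient of $B^{\otimes p}$ on which symmetric polynomials act by scalars.

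\subsubsection{Proof of Theorem~\ref{th:flag}(2)}\label{sss:flag2}
Localization to the fixed points gives
$$\chi(\pi_*(fv))=\int_vh(\cV)\,f(\xi,h(\xi))\qquad\text{for }f\in R,\ v\in\upH_*(\Fl).$$
Since $R$ preserves $\upH_*(\Sp_\gamma)$, the classes $P(\cV_S)$ vanish on $\Sp_\gamma$.

Conversely, put $y^S=\prod_{i\in S}y_i$. Let $\mathcal S$ be any family of subsets such that the $y^S$, $S\in\mathcal S$, span
\begin{equation}\label{span}
\CC[y_1,\dots,y_p]\big/\big((y_1-1)^2,\dots,(y_p-1)^2,\ \textstyle\sum_i(y_i-1)\big).
\end{equation}
The family of all subsets qualifies. Put $R_{\mathcal S}=\sum_{S\in\mathcal S}\CC[\xi]y^S$. Suppose that $v\in\upH_*(\Fl)$ is orthogonal to the ideal generated by the $P(\cV_S)$ with $S\in\mathcal S$. Then $\pi_*(fv)\in\upH_*(X_q)$ for all $f\in R_{\mathcal S}$. We must show that $v\in\upH_*(\Sp_q)$.

Let $B$ be supported at $(z_0,y_0)$, with $r=2$. Then $(y-y_0)^2\in(z-z_0)B$. After rescaling $y$, the fiber $\cP_B$ modulo the $\xi_i-z_0$ is thus a quotient of \eqref{span}. By Nakayama's lemma, $R_{\mathcal S}$ spans $\cP_B$.

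Since the pairing is perfect, the maps $\phi\mapsto g\,\Alt(f\phi)$, with $g\in R$ and $f\in R_{\mathcal S}$, generate $\mathcal End(\cP)\otimes\cO(1)$ near $B$. Express the identity in terms of them and clear denominators. We get $F\in A_\CC^{m+1}$, nonzero at $B$, and $F_l\in A_\CC^m$, such that
$$F\phi=\sum_lF_l\,g_l\,\Alt(f_l\phi)\qquad\text{for all }\phi\in R.$$
By the independence of automorphisms, $\sum_l F_lg_lw(f_l)$ equals $F$ for $w=1$ and vanishes for all other $w\in S_p$. By \eqref{pipi}, we get the identity of operators
$$F/\Delta^{m+1}=\sum_l(F_l/\Delta^m)\,g_l\,\pi^*\pi_*f_l .$$
The classes $\pi^*\pi_*(f_lv)$ lie in $\upH_*(\Sp_{q+p})$. So if we regard $v$ as an element of $\sM_\CC[\Delta^{-1}]$ in the degree $k=q$, then $Fv\in\sM_\CC$. As $B$ was arbitrary, Corollary~\ref{c:ext} gives $v\in\upH_*(\Sp_q)$.\qed

\subsubsection{Proof of Theorem~\ref{th:flag}(3)}
All the equivariant cohomology rings in the conjecture are free over the equivariant parameter, and the restriction maps are surjective. By the graded Nakayama lemma, the conjecture is therefore equivalent to its non-equivariant form. That form says that the $p$ intervals $S=\{i+1,\dots,p\}$, $1\le i\le p$, suffice in part (2).

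For $p=2$, the ring \eqref{span} is spanned by $1,y_2$. For $p=3$, it is spanned by $1,y_3,y_2y_3$. So Section~\ref{sss:flag2} proves the conjecture for $p\le3$. For $q=1$, the relations kill all Chern classes of $\cV$, and the classes $c_1(\cV_S)$ kill all the $\xi_i$. So the conjecture holds in this case too.

Now let $p\ge4$ and $q\ge2$, so that $\delta=(p-1)(q-1)/2\ge1$. The ring $\upH^*(\Fl,\QQ)$ is a polynomial ring on $\mathrm{ch}_1(\cV),\dots,\mathrm{ch}_{p-1}(\cV)$ over the coinvariant algebra of the $\xi_i$. It therefore has the graded quotient
$$Q=\QQ[\theta,\xi_1,\dots,\xi_p]\big/\big(\xi_1^2,\dots,\xi_p^2,\ \textstyle\sum_i\xi_i\big),$$
in which $c_1(\cV)=\theta$ and $\mathrm{ch}_k(\cV_S)=0$ for all $k\ge2$ and all $S$.

Taking the columns $z^{j-1-\beta_j}(h-1)^{\beta_j}$ with $0\le\beta_j<j$ shows that $h_1^k\in W_n$ for $0\le k\le\binom n2$. Hence $h_1^k\in W(C)$ for $0\le k\le\delta$. So the image of $W(C)^\perp$ in $\Lambda_\QQ/(\mathrm{ch}_2,\mathrm{ch}_3,\dots)=\QQ[c_1]$ lies in $(c_1^{\delta+1})$. The conjectured ideal thus maps into the ideal of $Q$ generated by the $p$ elements $c_1(\cV_S)^{\delta+1}$.

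In degree $\delta+1$, that ideal has dimension at most $p$. The monomials of degree at most two in $\xi$ show that $Q$ has dimension at least
$$1+(p-1)+\Big(\tbinom p2-p\Big)=\tbinom p2>p$$
in the same degree. But $\dim\Sp_{q/p}=\delta$ by \cite{LS}, so $\upH^{2\delta+2}(\Sp_{q/p})=0$. Hence the conjectured ideal is strictly smaller than the kernel.\qed

\end{document}
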